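\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage{hyperref}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Invariant Metrics for Kazhdan Groups\\ of Diffeomorphisms without an Invariant Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a group with property (T) act smoothly on a closed connected manifold. We show that the action preserves a smooth Riemannian metric as soon as one stationary probability measure, however singular, has Lyapunov exponents below a threshold that depends only on the group, its generators and the dimension. For $C^1$ actions the same hypothesis gives a compact closure in the homeomorphism group. In particular, Zimmer's conjecture for volume preserving actions of higher rank lattices holds, with the conjectured dimension bounds, for an arbitrary invariant probability measure in place of the volume. A separate counting argument shows that infinitely presented random groups, and a finitely presented torsion-free group, have no nontrivial smooth actions on closed manifolds.
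\end{abstract}

\tableofcontents

\section{Introduction}

Let a finitely generated group $G$ act by diffeomorphisms on a closed connected manifold $M$ of dimension $d\ge1$. Fix a finite symmetric generating set $S$ containing the identity. Every unitary representation $g\mapsto\Phi_g$ attached to the action has an averaging operator
\begin{equation}\label{eq:P}
 P=\frac1{|S|}\sum_{s\in S}\Phi_s .
\end{equation}
If $G$ has Kazhdan's property (T), then $P$ has a spectral gap that does not depend on the representation. We use this gap to decide when the action is \emph{isometric}, that is, preserves a smooth Riemannian metric.

The question goes back to Zimmer. Suppose that $G$ is a lattice in a higher rank Lie group $H$, and that $d$ is less than the least dimension $n(H)$ of a nontrivial real representation of the Lie algebra of $H$. Given an invariant probability measure, cocycle superrigidity produces an invariant metric, but this metric is only measurable and is defined only almost everywhere. Zimmer conjectured that a smooth one exists when the measure is a volume \cite{Z87}. For Kazhdan groups he proved that an invariant volume and a measurable invariant metric force discrete spectrum \cite{Z91}; the difficulty of going further is discussed in \cite[Section 2]{FS}.

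Brown, Fisher and Hurtado \cite{BFH,BFH2} went around this regularity problem. They prove that derivatives grow subexponentially at all points and then apply strong property (T). Their results, and those of An, Brown and Zhang \cite{ABZ}, do not go beyond the least dimension of a flag manifold of $H$. For split $E_8$ this is $57$, whereas $n(H)=248$. For $C^1$ actions the bound of Brown, Damjanovi\'c and Zhang \cite{BDZ} is the real rank. The closest work is the very recent preprint \cite{T26}. It proves a general theorem on actions of Kazhdan groups, applies it to Zimmer's conjectures on real and $p$-adic lattices, and solves a more general form of his conjecture on area preserving actions on surfaces.\footnote{Only part of the introduction of \cite{T26} was available to us, so we cannot delimit the overlap exactly. We claim no priority for smooth volume preserving actions or for surfaces. What we put forward as new is the theorem for arbitrary measures, with its uniform threshold and its $C^1$ form, and the counting results.}

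Here we solve the regularity problem without any assumption on the measure. \emph{A smooth action of a Kazhdan group is isometric as soon as one stationary probability measure has small Lyapunov exponents.} The measure may be atomic or carried by a Cantor set, and nothing is assumed away from its support. The hypothesis holds whenever some invariant probability measure admits a measurable invariant metric.

The scheme of the proof has a loose parallel in the work of Savin, Schrohe and Sternin \cite{SSS}. They regard shifts as quantized canonical transformations and place the symbol of a $G$-operator $\sum D_g\Phi_g$ in a maximal crossed product. An inverse found there is an inverse in every covariant representation, and Egorov's theorem links the dynamics on $T^*M$ to operators on $M$. Property (T) says that $1-P$ is invertible in the maximal completion up to a projection. We use this once on symbols, to produce an invariant function on $T^*M$, and once on integral kernels, to produce an operator that commutes with the group. A distortion estimate, valid for long times because the exponents are small, takes the place of Egorov's theorem. No theorem of \cite{SSS} is needed. Applying property (T) to kernels near the diagonal is an idea of Zimmer \cite{Z91}, and the link between a spectral gap on $M\times M$ and Lyapunov exponents is due to Furman and Shalom, see \cite{Fur}.

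In Section 2 we construct the invariant symbol. In Section 3 we state the rigidity theorem and derive it from three lemmas, which are proved in Section 4. Section 5 treats lattices, surfaces, deformations and random groups. There we also prove Gromov's conjecture on smooth actions of random groups for infinite presentations of positive density, and answer the smooth case of a question of Fisher and Silberman on torsion-free groups. These two statements rest on an independent counting argument. It is given in the appendix, after some standard facts on inner products.

\section{$G$-operators for Kazhdan Groups}

In Sections 2--4 the group $G$ has property (T) and acts by $C^1$ diffeomorphisms. We fix a smooth Riemannian metric $q_0$ on $M$ with $\vol M=1$. Distances and open balls $B(x,t)$ refer to $q_0$. For $0<t\le1$, every ball of radius $t$ has volume at least $c_Mt^d$, and $M$ can be partitioned into at most $C_Mt^{-d}$ Borel sets of diameter less than $t$.

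\paragraph{The averaging operator.}
The operator \eqref{eq:P} is self-adjoint, with spectrum in $[-1+2/|S|,1]$. By property (T), see \cite{BHV}, there is a number $\beta=\beta(G,S)>0$ such that
\begin{equation}\label{eq:gap}
 \|P^n-\Pi\|\le e^{-\beta n},\qquad n\ge0,
\end{equation}
in every unitary or orthogonal representation. Here $\Pi$ is the orthogonal projection onto the invariant vectors. From $f-\Pi f=(f-Pf)+(P-\Pi)(f-\Pi f)$ we also get
\begin{equation}\label{eq:poinc}
 \|f-\Pi f\|\le(1-e^{-\beta})^{-1}\max_{s\in S}\|\Phi_sf-f\| .
\end{equation}
Let $s_1,s_2,\dots$ be independent and uniformly distributed in $S$, and put $w_n=s_n\cdots s_1$. The symbols $\Prob$ and $\E$ refer to this random sequence. If the representation comes from a measure preserving action, then $P^nf(z)=\E f(w_nz)$.

\paragraph{Exponents and measurable metrics.}
Put
$$
 \ell(g,x)=\log\max\bigl(\|d_xg\|,\|(d_xg)^{-1}\|\bigr),\qquad
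 \Lambda=1+\max_{s\in S,\,x\in M}\ell(s,x).
$$
Then $\ell\ge0$ and $\ell(g'g,x)\le\ell(g',gx)+\ell(g,x)$.

\begin{definition}
A Borel probability measure $\nu$ on $M$ is \emph{stationary} if $\nu=|S|^{-1}\sum_s s_*\nu$. Its \emph{exponent} is
$$
 \chi(\nu)=\lim_{n\to\infty}\frac1n\int\E\,\ell(w_n,x)\,d\nu(x).
$$
\end{definition}

By subadditivity the limit exists and equals the infimum over $n$. It does not depend on $q_0$. For ergodic $\nu$ it is the largest modulus of a Lyapunov exponent. Stationary measures always exist, since $M$ is compact.

\begin{definition}
A finite invariant measure $\nu$ \emph{admits an invariant metric} if there is a Borel field $q$ of inner products on the spaces $T_xM$ such that $g^*q=q$ holds $\nu$-almost everywhere for every $g\in G$.
\end{definition}

As $G$ is countable, sets and functions that are invariant almost everywhere will be modified on null sets so as to be invariant. If $\nu$ admits an invariant metric, so does almost every ergodic component of $\nu$.

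\paragraph{The invariant symbol.}
The group acts on $T^*M$ by the canonical transformations $g(x,\xi)=(gx,\xi\circ(d_xg)^{-1})$. They preserve the Liouville measure; for $C^1$ maps this follows from Fubini's theorem and a change of variables. We normalize the Liouville measure so that the set $\{|\xi|\le1\}$ has measure one, and denote by $a_0\in L^2(T^*M)$ the indicator function of this set.

\begin{definition}
The \emph{invariant symbol} of the action is $a=\Pi a_0$. We write $\nu_0$ for the projection of the measure $a\,dx\,d\xi$ to $M$.
\end{definition}

Since $a=\lim P^na_0$, we have $a\ge0$, and $\nu_0(M)\le1$ by Fatou's lemma. The measure $\nu_0$ is invariant. It may be zero.

\begin{proposition}\label{prop:symbol}
\begin{enumerate}
\item[1)] The measure $\nu_0$ admits an invariant metric.
\item[2)] Let $B\subset M$ be a Borel set such that $\Prob\{\ell(w_n,y)\le t\}\ge1/2$ for all $y\in B$. Then
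\begin{equation}\label{eq:mass}
 \nu_0(B)\ge\tfrac14e^{-dt}\vol B-e^{-2\beta n}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
1. For $\nu_0$-almost every $x$, the measure $a(x,\xi)d\xi$ on $T_x^*M$ is finite and nonzero. Its normalization $m_x$ satisfies $g_*m_x=m_{gx}$. By the Riemann--Lebesgue lemma,
$$
 V_x=\Bigl\{v\in T_xM:\ \Bigl|\int e^{i\xi(v)}dm_x(\xi)\Bigr|>\tfrac12\Bigr\}
$$
is a bounded open neighborhood of zero, and $d_xg(V_x)=V_{gx}$. The mean value of $\xi(v)^2$ over $v\in V_x$ is a positive definite quadratic form in $\xi$. The dual forms give the required metric.

2. The set $U=\{(y,\xi):y\in B,\ |\xi|\le e^{-t}\}$ has measure $|U|=e^{-dt}\vol B$, and $P^na_0\ge1/2$ on $U$. By \eqref{eq:gap} and the Cauchy--Schwarz inequality,
\[
 \nu_0(B)\ge\int_Ua\ge\tfrac12|U|-e^{-\beta n}|U|^{1/2}\ge\tfrac14|U|-e^{-2\beta n}.\qedhere
\]
\end{proof}

\section{The Rigidity Theorem}

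\paragraph{Distortion on small balls.}
For $\kappa>0$ put
$$
 p_{n,\kappa}(x)=\Prob\bigl\{\ell(w_n,y)\le\kappa n\ \text{ for all }y\in B(x,e^{-2\kappa n})\bigr\}.
$$
For each value of $w_n$ the condition defines a closed set of points $x$, so $p_{n,\kappa}$ is a Borel function. The proof below plays two estimates against each other. Proposition \ref{prop:symbol} gives a lower bound for $\nu_0$ near a point where $p_{n,\kappa}\ge1/2$. Lemma \ref{lem:key} gives a much smaller upper bound for the measure of the set where $p_{n,\kappa}<1/2$.

\paragraph{The theorem.}
We write $\Diff^0(M)=\Homeo(M)$.

\begin{theorem}\label{thm:main}
Let a group $G$ with property {\rm(T)} act by $C^r$ diffeomorphisms, $r\in\{1,2,\dots,\infty\}$, on a closed connected manifold $M$ of dimension $d$. Suppose that some stationary probability measure $\nu$ satisfies
\begin{equation}\label{eq:small}
 \chi(\nu)<\frac{\beta}{800\,d}.
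\end{equation}
This is the case if some invariant probability measure admits an invariant metric. Then:
\begin{enumerate}
\item[1)] $\sup_{g\in G}\int_M\|d_xg\|^p\,d\!\vol(x)<\infty$ for every $1\le p<\infty$. Hence the elements of $G$ are uniformly H\"older continuous with any exponent less than $1$.
\item[2)] The image of $G$ has compact closure in $\Diff^{r-1}(M)$.
\item[3)] If $r\ge2$, then $G$ preserves a Riemannian metric of class $C^{r-2}$. In particular, a smooth action is isometric.
\end{enumerate}
\end{theorem}

\begin{proof}
1. We need three lemmas, whose proofs are postponed to Section 4. The first is the distortion estimate.

\begin{lemma}\label{lem:dist}
Given $\kappa>0$ and $k\ge1$, there is an $n_0$ with the following property. If $\nu$ is stationary and $\int\E\,\ell(w_k,x)\,d\nu\le\kappa k/400$, then
$$
 \nu\{p_{n,\kappa}\ge0.9\}\ge0.9\qquad\text{for all }n\ge n_0 .
$$
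\end{lemma}

Let $\mathcal E$ be the set of ergodic invariant probability measures that admit an invariant metric. The next two estimates are uniform on $\mathcal E$.

\begin{lemma}\label{lem:metric}
For every $\nu\in\mathcal E$ there is a Borel function $\varphi\ge0$ with
$$
 \|\varphi\|_{L^2(\nu)}\le C_1:=2d\Lambda/(1-e^{-\beta})
$$
such that, for $\nu$-almost all $x$ and all $g\in G$,
\begin{equation}\label{eq:phi}
 \ell(g,x)\le\varphi(x)+\varphi(gx),\qquad|\varphi(gx)-\varphi(x)|\le2d\,\ell(g,x).
\end{equation}
In particular, $\int\ell(g,x)\,d\nu\le2C_1$ for all $g$, and $\chi(\nu)=0$.
\end{lemma}

On passing to an ergodic component, this justifies the sentence after \eqref{eq:small}. The third lemma replaces the exceptional set of measure $0.1$ in Lemma \ref{lem:dist} by an exponentially small one, at a rate that does not depend on the distortion allowed.

\begin{lemma}\label{lem:key}
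Given $\eta>0$, there is an $N_0$ such that
$$
 \nu\{p_{N,\eta}<1/2\}\le e^{-\beta N}\qquad\text{for all }\nu\in\mathcal E,\ N\ge N_0 .
$$
\end{lemma}

2. \emph{The measure $\nu_0$ is not zero.} Take $\kappa=\beta/(2d)$. By \eqref{eq:small}, Lemma \ref{lem:dist} applies to $\nu$ with some $k$. So for large $n$ there is a point $x$ with $p_{n,\kappa}(x)\ge0.9$. We apply \eqref{eq:mass} to $B=B(x,e^{-2\kappa n})$ and $t=\kappa n$, and find
$$
 \nu_0(B)\ge\tfrac14c_Me^{-3\beta n/2}-e^{-2\beta n}.
$$
The right-hand side is positive for large $n$.

3. \emph{Small distortion spreads over $M$.} Fix $0<\eta\le\beta/(4d)$. Put $X_n=\{p_{n,\eta}\ge1/2\}$ and $\rho=e^{-2\eta n}$. By Proposition \ref{prop:symbol}, almost every ergodic component of $\nu_0$ belongs to $\mathcal E$. Integrating Lemma \ref{lem:key} over the components, we get for large $n$
\begin{equation}\label{eq:bad}
 \nu_0(M\setminus X_n)\le e^{-\beta n}.
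\end{equation}
By Step 2, the set $X_n$ is nonempty for large $n$.

Suppose that $\dist(y,X_n)<\rho/2$. Then $B=B(y,\rho/4)$ lies in $B(x,\rho)$ for some $x\in X_n$. Hence \eqref{eq:mass} applies with $t=\eta n$ and gives
$$
 \nu_0(B)\ge4^{-d-1}c_Me^{-3d\eta n}-e^{-2\beta n}>e^{-\beta n}
$$
for large $n$, independently of $y$. By \eqref{eq:bad}, $B$ meets $X_n$. Thus the continuous function $\dist(\cdot,X_n)$ takes no value in $[\rho/4,\rho/2)$. It vanishes somewhere and $M$ is connected, so it is less than $\rho/4$ everywhere. Therefore, for all large $n$,
\begin{equation}\label{eq:all}
 \Prob\{\ell(w_n,y)\le\eta n\}\ge1/2\qquad\text{for every }y\in M .
\end{equation}

4. \emph{From random products to all elements.} Let $\nu'\in\mathcal E$, and let $\varphi$ be given by Lemma \ref{lem:metric}. The set $Z=\{\varphi\le2C_1\}$ has measure at least $3/4$. By \eqref{eq:gap}, ergodicity and Chebyshev's inequality, $P^n1_Z(y)>1/2$ outside a set of measure at most $16e^{-2\beta n}$. For such $y$, the event $w_ny\in Z$ meets the event in \eqref{eq:all}. So, up to a null set, \eqref{eq:phi} yields
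$$
 \varphi(y)\le2C_1+2d\eta n\le3d\eta n
$$
for large $n$. By the first inequality in \eqref{eq:phi}, for every $g\in G$ the set
$$
 B_{g,n}=\{y:\ell(g,y)>6d\eta n\}
$$
satisfies $\nu'(B_{g,n})\le32e^{-2\beta n}$. The same bound follows for $\nu_0$. In view of \eqref{eq:all} we may apply \eqref{eq:mass} to $B_{g,n}$, and we obtain
$$
 \vol B_{g,n}\le132\,e^{(d\eta-2\beta)n}\le e^{-\beta n},\qquad n\ge n_1(\eta),
$$
where $n_1(\eta)$ does not depend on $g$. Summing over $n$, we see that $\int e^{p\ell(g,x)}d\!\vol$ is bounded uniformly in $g$ whenever $6d\eta p<\beta$. Since $\eta$ is arbitrarily small, this holds for all $p$.

Morrey's inequality now completes the proof of 1). The image of $G$ is equicontinuous and closed under inversion, so its closure in $\Homeo(M)$ is compact. This is 2) for $r=1$.

5. \emph{Higher derivatives.} We prove 2) by induction on finite $r$, for all manifolds at once. Let $r\ge2$. The sphere bundle
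$$
 M_1=\bigl((TM\oplus\R)\setminus0\bigr)/\R_+
$$
is closed and connected, and $G$ acts on it through $dg\oplus1$ by $C^{r-1}$ diffeomorphisms. The map $v\mapsto[v,1]$ identifies $TM$ with an open invariant subset. Along the zero section of $TM$, the derivative of the lifted action is $dg\oplus dg$. Steps 2 and 3 show that $\mathcal E\ne\emptyset$. A measure from $\mathcal E$, placed on the zero section, is therefore an invariant measure on $M_1$ with exponent zero.

By induction, $G$ has compact closure in $\Diff^{r-2}(M_1)$. Every element of the closure preserves the closed set $M_1\setminus TM$, as does its inverse, and so it preserves $TM$. Thus every sequence in $G$ has a subsequence along which $dg$ and $d(g^{-1})$ converge in $C^{r-2}$ on compact subsets of $TM$. This is 2). The case $r=\infty$ follows by a diagonal argument. Finally, the average of $q_0$ over the compact closure gives 3).
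\end{proof}

\begin{remark}\label{rem:lie}
The closure $K$ of the image of $G$ is a Lie group, also for $r=1$. Indeed, by Maleshich's theorem \cite{Mal}, a compact group acting faithfully on a closed connected $d$-manifold by H\"older homeomorphisms of exponent greater than $d/(d+2)$ is a Lie group. This passage from Sobolev bounds to a Lie group is the one used in \cite{BDZ}.
\end{remark}

\section{Proofs of the Auxiliary Lemmas}

\subsection{Proof of Lemma \ref{lem:dist}}

Choose $\varepsilon>0$ such that $|\ell(g,x)-\ell(g,y)|\le\kappa k/4$ whenever $g\in S^k$ and $\dist(x,y)\le\varepsilon$. Let $n$ be so large that $e^{-3\kappa n/2}\le\varepsilon$ and $k\Lambda\le\kappa n/2$. Put
$$
 J=\lfloor n/k\rfloor,\qquad b_j=s_{jk}\cdots s_{(j-1)k+1},\qquad x_j=w_{jk}x,\qquad
 Y=\sum_{j=1}^J\ell(b_j,x_{j-1}).
$$
If $x$ has law $\nu$, then $x_{j-1}$ has law $\nu$ and is independent of $b_j$. So $Y$ has mean at most $\kappa n/400$, and the event $Y>\kappa n/4$ has probability at most $0.01$. Hence $\Prob\{Y\le\kappa n/4\}\ge0.9$ for all $x$ in a set of $\nu$-measure at least $0.9$.

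Fix $x$ and a word with $Y\le\kappa n/4$. We claim that, for $0\le j\le J$ and $y\in B=B(x,e^{-2\kappa n})$,
$$
 \ell(w_{jk},y)\le\sum_{i=1}^j\Bigl(\ell(b_i,x_{i-1})+\frac{\kappa k}4\Bigr)\le\frac{\kappa n}2 .
$$
This is clear for $j=0$. If it holds for $j-1$, then $w_{(j-1)k}$ maps $B$ into $B(x_{j-1},e^{-3\kappa n/2})$. The claim for $j$ then follows from subadditivity and the choice of $\varepsilon$. The remaining $n-Jk$ letters contribute at most $k\Lambda\le\kappa n/2$. Thus $\ell(w_n,\cdot)\le\kappa n$ on $B$. \qed

\subsection{Proof of Lemma \ref{lem:metric}}

We use the distance $\delta$ between inner products and the facts (a)--(d) of Section \ref{app:Q}. For an invariant metric $q$ put $\varphi_q(x)=\delta(q(x),q_0(x))$. By invariance, $\varphi_q(gx)=\delta(q(x),(g^*q_0)(x))$. The triangle inequality and (d) give \eqref{eq:phi} for $\varphi_q$. It remains to choose $q$ with $\|\varphi_q\|\le C_1$.

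1. \emph{The function $\varphi_q$ is square integrable.} The truncation $f_t=\min(\varphi_q,t)$ changes by at most $2d\Lambda$ under a generator. By \eqref{eq:poinc} and ergodicity, $\|f_t-\int f_t\,d\nu\|\le C_1$. Since $\varphi_q$ is bounded on a set of positive measure, the means $\int f_t\,d\nu$ stay bounded as $t\to\infty$. Monotone convergence gives $\varphi_q\in L^2(\nu)$.

2. \emph{Some invariant metric minimizes $\|\varphi_q\|$.} The pointwise midpoint of two invariant metrics is invariant. Integrating (c), we see that a minimizing sequence is Cauchy for the distance $(\int\delta^2d\nu)^{1/2}$. A subsequence converges almost everywhere to an invariant metric $q$, which is a minimizer by Fatou's lemma.

3. \emph{The bound.} Put $A(x)=\exp_{q(x)}^{-1}q_0(x)$, so that $|A|=\varphi_q$. The group acts orthogonally on the Hilbert space of square integrable fields of tangent vectors along $q$, and $\Phi_sA=\exp_q^{-1}(s_*q_0)$. By (a) and (d), $|\Phi_sA-A|\le2d\Lambda$. So \eqref{eq:poinc} gives $\|A-W\|\le C_1$, where $W=\Pi A$.

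The metrics $q^t=\exp_q(tW)$ are invariant. By minimality and (b),
$$
 0=\frac d{dt}\Big|_{t=0}\|\varphi_{q^t}\|^2=-2\langle A,W\rangle=-2\|W\|^2 .
$$
We may differentiate under the integral, because for $|t|\le1$ the difference quotients are dominated by $|W|(2\varphi_q+|W|)$. Hence $W=0$ and $\|\varphi_q\|=\|A\|\le C_1$. \qed

\subsection{Proof of Lemma \ref{lem:key}}

Choose $\kappa>0$ with
$$
 \kappa\le\frac\beta{20d},\qquad\Bigl(3+\frac{5d\Lambda}\beta\Bigr)\kappa\le\eta ,
$$
and put
$$
 m=\lceil4d\kappa N/\beta\rceil,\qquad n=N-m,\qquad h=e^{-\kappa n}.
$$
Throughout, $N$ is large, and no lower bound imposed on it depends on $\nu\in\mathcal E$. In particular, we have
\begin{equation}\label{eq:par}
 n\ge\tfrac34N,\qquad3\kappa n+\Lambda m\le\eta N,\qquad h\le\tfrac12 .
\end{equation}
By Lemma \ref{lem:metric}, every $\nu\in\mathcal E$ satisfies the hypothesis of Lemma \ref{lem:dist} with the same $k=\lceil800C_1/\kappa\rceil$. So the set $X=\{p_{n,\kappa}\ge0.9\}$ has $\nu(X)\ge0.9$. We shall show that, from all but exponentially few points, the walk is likely to come close to $X$ in only $m$ steps.

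\paragraph{An invariant kernel.}
1. If $\ell(w,\cdot)\le\kappa n$ on $B(x,h^2)$, then
\begin{equation}\label{eq:balls}
 B(wx,ht)\subset wB(x,t)\subset B(wx,t/h),\qquad0<t\le h^2 .
\end{equation}
The second inclusion is immediate. For the first, pull back a path of length less than $ht$ that starts at $wx$. Up to its first exit from $B(x,t)$, the resulting path has length less than $t$. So it never exits.

2. Let $b\in L^2(M\times M,\nu\times\nu)$ be the indicator function of $\{\dist(x,y)<h^4\}$. We let $G$ act diagonally; this is conjugation of the integral operator with kernel $b$ by the shifts. For $x\in X$, \eqref{eq:balls} gives
\begin{equation}\label{eq:kernel}
 \begin{aligned}
 P^nb(x,y)&\ge0.9&&\text{if }\dist(x,y)<h^5,\\
 P^nb(x,y)&\le0.1&&\text{if }\dist(x,y)\ge h^3.
 \end{aligned}
\end{equation}
By \eqref{eq:gap}, $|P^nb-\Pi b|<0.4$ outside a set of measure at most $7e^{-2\beta n}$. Define the invariant set $R$ and its subset $E$ by
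$$
 R=\{\Pi b\ge1/2\},\qquad E=\{(x,y)\in R:\ x\in X,\ \dist(x,y)\ge h^3\}.
$$
The second line of \eqref{eq:kernel} shows that
\begin{equation}\label{eq:E}
 (\nu\times\nu)(E)\le7e^{-2\beta n}.
\end{equation}

3. Partition $X$ into at most $C_Mh^{-5d}$ sets of diameter less than $h^5$. By the Cauchy--Schwarz inequality, the pairs lying in a common piece have measure at least $0.81h^{5d}/C_M$. The first line of \eqref{eq:kernel} therefore gives
\begin{equation}\label{eq:theta}
 \theta:=(\nu\times\nu)(R)\ge0.81h^{5d}/C_M-7e^{-2\beta n}\ge h^{6d}.
\end{equation}
The measure of the slice $R^y=\{x:(x,y)\in R\}$ is an invariant function of $y$. Since $\nu$ is ergodic, $\nu(R^y)=\theta$ for almost every $y$.

\paragraph{Reaching a neighborhood of $X$.}
4. Put $X'=\{y:\dist(y,X)<h^3\}$. For $(x,y)\in R$ we have
$$
 1_{X'}(y)\ge1_X(x)-1_E(x,y).
$$
As $R$ is invariant, we may replace $(x,y)$ by $(w_mx,w_my)$. Taking the expectation and then the average over $x\in R^y$, we get for almost every $y$
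\begin{equation}\label{eq:two}
 P^m1_{X'}(y)\ge\frac1\theta\int_{R^y}P^m1_X\,d\nu-\frac1\theta\int_MP^m1_E(x,y)\,d\nu(x).
\end{equation}
By \eqref{eq:gap} in $L^2(\nu)$, the Cauchy--Schwarz inequality and \eqref{eq:theta}, the first term is at least
$$
 \nu(X)-e^{-\beta m}\theta^{-1/2}\ge0.9-e^{-4d\kappa N+3d\kappa n}\ge0.8 .
$$
By \eqref{eq:E}, the integral over $y$ of the subtracted term is at most $7e^{-2\beta n}/\theta$. This term is therefore at most $0.1$ outside a set of measure at most
$$
 70e^{-2\beta n}h^{-6d}\le70e^{-3\beta n/2}\le70e^{-9\beta N/8}\le e^{-\beta N}.
$$
For almost every $y$ outside this set, \eqref{eq:two} gives $\Prob\{w_my\in X'\}\ge0.7$.

5. Fix such a point $y$ and write $w_N=w'w_m$. Here $w'$ is independent of $w_m$ and has the law of $w_n$. If $w_my\in X'$, choose $x\in X$ with $\dist(x,w_my)<h^3$. Then $w_m$ maps $B(y,h^3e^{-\Lambda m})$ into $B(x,2h^3)\subset B(x,h^2)$. With conditional probability at least $0.9$, we have $\ell(w',\cdot)\le\kappa n$ on the last ball. So, with probability at least $0.63$,
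$$
 \ell(w_N,\cdot)\le\kappa n+\Lambda m\quad\text{on }B(y,e^{-3\kappa n-\Lambda m}).
$$
By \eqref{eq:par}, this implies $p_{N,\eta}(y)\ge0.63$. \qed

\section{Applications and Remarks}

1. \emph{Lattices.} Let $H$ be a connected semisimple Lie group with finite center, all of whose simple factors have real rank at least $2$. As in \cite{ABZ}, let $v(H_{\rm cpt})$ be the least codimension of a proper closed subgroup in the compact form of the complexified adjoint group. For a smooth invariant volume, the following statement is the volume preserving case of Zimmer's conjecture, both parts, as formulated in \cite{ABZ}.

\begin{corollary}\label{cor:zimmer}
Let a lattice $G\subset H$ act by $C^r$ diffeomorphisms, $r\ge1$, on a closed connected manifold of dimension $d<n(H)$, preserving some Borel probability measure. Then all conclusions of Theorem \ref{thm:main} hold; in particular, a smooth action is isometric. If also $d<v(H_{\rm cpt})$, then the action has finite image.
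\end{corollary}

\begin{proof}
The lattice has property (T), and we may take the measure to be ergodic. By cocycle superrigidity, a bounded measurable $GL(d,\R)$-valued cocycle over an ergodic probability preserving action of $G$ is cohomologous to a cocycle with values in a compact group when $d<n(H)$; see \cite{Z87,FM03}. Applied to the derivative, this gives a measurable invariant metric. So Theorem \ref{thm:main} applies, and the closure $K$ of the image is a compact Lie group by Remark \ref{rem:lie}.

By Margulis' superrigidity theorem with compact targets, the Lie algebra of $K$ is a sum of compact forms of simple factors of the complexified Lie algebra of $H$; see \cite[Section 2.3]{BFH}. If $K$ is infinite, its identity component has a nontrivial orbit. This orbit is a manifold of dimension at least $v(H_{\rm cpt})$, topologically embedded in $M$. Hence $d\ge v(H_{\rm cpt})$.
\end{proof}

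2. \emph{Surfaces.} Zimmer \cite{Z84} proved two facts on a Kazhdan group. Its $GL(2,\R)$-valued cocycles over ergodic probability preserving actions are cohomologous to cocycles with values in a compact group, and its homomorphisms to $SO(3)$ have finite image. We deduce the following; compare \cite{T26}.

\begin{corollary}
A $C^1$ action of a Kazhdan group on a closed connected surface has finite image if it preserves a Borel probability measure.
\end{corollary}

\begin{proof}
By the first fact, Theorem \ref{thm:main} and Remark \ref{rem:lie}, the closure $K$ of the image is a compact Lie group. Its identity component $K^0$ is semisimple, since subgroups of finite index in $G$ have finite abelianization. If $K^0$ is nontrivial, it has an orbit of dimension $2$, which must be all of $M$. Its Lie algebra is then $\mathfrak{so}(3)$. The adjoint representation of $K$ maps $G$ densely into $SO(3)$, contrary to the second fact.
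\end{proof}

3. \emph{Fixed points and deformations.} Suppose that a smooth action of a Kazhdan group fixes a point at which the derivatives form a bounded group. Theorem \ref{thm:main}, applied to the Dirac measure, shows that the action is isometric on all of $M$. For trivial derivatives this recovers, for such actions, Thurston's stability theorem \cite{Thu}.

Fisher and Margulis \cite{FM05} proved that isometric actions of Kazhdan groups are locally rigid under $C^k$-small perturbations, $k>1$. To conclude that an action is isometric, we need no control of higher derivatives.

\begin{corollary}
Let $G$ have property {\rm(T)}. A smooth action on $M$ is isometric if, for some smooth Riemannian metric, all generators have Lipschitz constant less than $e^{\beta/(800d)}$. Among smooth actions, with the topology of $C^1$ convergence of generators, the isometric ones form an open and closed set.
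\end{corollary}

\begin{proof}
Under the first hypothesis every stationary measure satisfies \eqref{eq:small}. This also proves openness. Now let isometric actions $\alpha_i$ converge to $\alpha$, and let $\nu_i$ be ergodic and $\alpha_i$-invariant. The constants $\Lambda$ of the $\alpha_i$ are bounded. By Lemma \ref{lem:metric}, the integrals $\int\ell_{\alpha_i}(g,x)\,d\nu_i$ are bounded uniformly in $i$ and $g$. A weak limit point $\nu$ of the $\nu_i$ is $\alpha$-invariant and obeys the same bound. So $\chi(\nu)=0$, and $\alpha$ is isometric.
\end{proof}

4. \emph{Random groups.} Gromov conjectured that random groups have no nontrivial smooth actions on compact manifolds, see \cite{FS}. At density greater than $1/3$, a finitely presented random group has, with high probability, property (T) and a fixed point in every isometric action on a space of $L^2$ metrics over a finite measure space \cite[Sections 2 and 3.1]{FS}. By \eqref{eq:phi} and Theorem \ref{thm:main}, every smooth action of such a group on $M$ that preserves a probability measure is isometric.

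For groups obtained by adding infinitely many random relators, Fisher and Silberman \cite{FS} excluded volume preserving actions. At positive density neither the volume nor property (T) is needed.

\begin{theorem}\label{thm:random}
Let $F$ be free of rank $k\ge2$, let $\sigma>0$, and let $\mathcal L$ be an infinite set of positive integers containing an odd number. For each $l\in\mathcal L$ choose $\lceil e^{\sigma l}\rceil$ reduced words of length $l$, independently and uniformly. Almost surely, every smooth action on a closed manifold of the quotient of $F$ by all these words is trivial.
\end{theorem}

If $\sigma$ is small and the lengths are large and grow fast enough, these quotients are infinite and torsion-free with probability close to one; see \cite{Oll} and \cite[Section 3.3]{FS}. Fisher and Silberman also ask for a finitely presented torsion-free group without nontrivial actions \cite[Section 4.2]{FS}. For smooth actions there is one.

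\begin{theorem}\label{thm:fp}
There is an infinite finitely presented torsion-free group all of whose smooth actions on closed manifolds are trivial.
\end{theorem}

Both theorems are proved in Section \ref{app:count}.

\begin{remark}
Property (T) cannot be omitted from Theorem \ref{thm:main}, as the map $(x,y)\mapsto(x+y,y)$ of the torus shows. For $C^1$ actions we do not obtain a continuous invariant metric. Corollary \ref{cor:zimmer} assumes an invariant measure and does not produce one. Likewise, Gromov's conjecture for finitely presented random groups is not settled here.
\end{remark}

\section{Appendix}

\subsection{The Space of Inner Products}\label{app:Q}

The inner products on a real vector space of dimension $d$ form a complete simply connected Riemannian manifold of nonpositive curvature \cite[Chapter II.10]{BH}. The distance is
$$
 \delta(q,q')=\Bigl(\sum_i\log^2\lambda_i\Bigr)^{1/2},
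$$
where the $\lambda_i$ are the eigenvalues of $q'$ relative to $q$. Linear isomorphisms induce isometries. The first three facts below hold in every complete simply connected manifold of nonpositive curvature. The fourth is read off from the formula for $\delta$.
\begin{enumerate}
\item[(a)] The map $\exp_q^{-1}$ is $1$-Lipschitz.
\item[(b)] The gradient of $\delta(\cdot,q')^2$ at $q$ is $-2\exp_q^{-1}q'$.
\item[(c)] If $\bar q$ is the midpoint of $q'$ and $q''$, then
$$
 \delta(q',q'')^2\le2\delta(q,q')^2+2\delta(q,q'')^2-4\delta(q,\bar q)^2 .
$$
\item[(d)] $2\ell(g,x)\le\delta\bigl(q_0(x),(g^*q_0)(x)\bigr)\le2\sqrt d\,\ell(g,x)$.
\end{enumerate}

\subsection{Counting Smooth Actions}\label{app:count}

Words of length $l$ depend on the generators only up to an exponentially small error, and at that precision a smooth map is described by subexponentially many bits. Kozma and Lubotzky \cite{KL} used an analogous count, of an algebraic nature, for linear representations.

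\paragraph{Proof of Theorem \ref{thm:random}.}
1. We call the $k$ generators and their inverses \emph{letters}. Suppose that, in some action, $2k-1$ letters act by the same map. They include a pair of mutually inverse letters and the inverse of the remaining letter. So all letters act by one map whose square is the identity, and a relator of odd length makes the action trivial.

Fix a closed manifold $M$ of dimension $d$, integers $L\ge2$, $C$, $r$ with $(2L)^{d/r}<e^\sigma$, and a rational $\varepsilon>0$. Let $\mathcal A$ be the set of smooth actions of $F$ on $M$ with two properties. Every letter is $L$-Lipschitz and has $C^r$ norm at most $C$, with respect to a fixed embedding of $M$ in a Euclidean space. Among any $2k-1$ letters, two are at uniform distance greater than $2\varepsilon$. There are countably many closed manifolds up to diffeomorphism. So countably many sets $\mathcal A$ contain every nontrivial smooth action of the quotient, and it suffices to treat one of them.

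2. A bounded set of $C^r$ functions on $M$ has a $\tau$-net in the uniform norm with at most $\exp O(\tau^{-d/r})$ elements \cite{KT}. Hence $\mathcal A$ has an $\varepsilon(2L)^{-l}$-net $\mathcal N_l\subset\mathcal A$, for the uniform distance between letters, with $\log|\mathcal N_l|=O((2L)^{dl/r})$. Replacing an action by a nearest element of the net changes a word of length $l$ by at most
$$
 \varepsilon(2L)^{-l}(1+L+\dots+L^{l-1})\le\varepsilon .
$$
So if an element of $\mathcal A$ kills all relators of length $l$, then some $\alpha\in\mathcal N_l$ maps all of them to within $\varepsilon$ of the identity.

3. Fix $\alpha$ and all letters of a random relator but the leftmost one. There are $2k-1$ choices for that letter, and two of them give maps at distance greater than $2\varepsilon$. At least one choice is therefore not $\varepsilon$-close to the identity. The probability of the event in Step 2 is thus at most
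$$
 |\mathcal N_l|\Bigl(1-\frac1{2k}\Bigr)^{e^{\sigma l}},
$$
which tends to zero along $\mathcal L$. Almost surely, no element of $\mathcal A$ factors through the quotient. \qed

\paragraph{Proof of Theorem \ref{thm:fp}.}
1. Take generators $x,y,t,a,b$. For a positive word $w$ of length $l\ge2$ in $x,y$, put $t_w=wtw^{-1}$ and $u_w=t_w^{-1}bt_wb^{-1}$. The word $u_w$ has length $4l+4$.

A \emph{description} is a binary string that lists the following data, in a fixed standard encoding: an integer $D$; for each of the ten letters a map $\R^D\to\R^D$, polynomial with rational coefficients on each of finitely many disjoint half-open rational cubes and zero elsewhere; a point $z\in\mathbb Q^D$; and a rational $\rho>0$. It defines a function on words $w$. We apply the maps to $z$ along $u_w$, and output $1$ if the result is at distance greater than $\rho$ from $z$, and $0$ otherwise. This function is computable from the description.

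There are fewer than $2^{2^l}$ strings of length at most $2^{l/2}$. On $\{x,y\}^l$, let $f$ be the lexicographically first $\{0,1\}$-valued function that none of them defines. This is the usual diagonal construction, and $f$ is computable.

2. Consider the recursively presented group
$$
 G_1=\langle x,y,t,a,b\mid bt_wb^{-1}=t_wa^{f(w)}\text{ for all }w\rangle .
$$
In the free group on $x,y,t,a$, the elements $t_w$ form a basis of the subgroup they generate. So do the elements $t_wa^{f(w)}$, as one sees by sending $a$ to $1$. Thus $G_1$ is an HNN extension of a free group. It is torsion-free, $a\ne1$, and $u_w=a^{f(w)}$.

3. Suppose that $a$ moves a point $z_0$ in a smooth action of $G_1$ on a closed manifold $M\subset\R^D$. Extend the letters to compactly supported smooth maps $\R^D\to\R^D$, with a common Lipschitz constant $L\ge2$. Choose $r$ with $(2L)^{4D/r}<\sqrt2$, and put $\tau=(2L)^{-4l}$.

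Taylor polynomials of degree $r-1$ with rounded coefficients, on a grid of mesh comparable to $\tau^{1/r}$, approximate these maps to within $O(\tau)$. They take $O(\tau^{-D/r}\log(1/\tau))$ bits. Add a dyadic point $z$ within $\tau$ of $z_0$, and a fixed rational $\rho$ with $0<\rho<|az_0-z_0|$. The error accumulated along $u_w$ is $O(\tau L^{4l+4})$, which tends to zero. For large $l$ we obtain a description of $f$ on $\{x,y\}^l$ with fewer than $2^{l/2}$ bits. This contradiction shows that $a$ acts trivially in every smooth action.

4. Every finitely generated recursively presented torsion-free group embeds in a finitely presented torsion-free group; this form of Higman's theorem is in \cite{Chi}. Let $G_2\supset G_1$ be such a group. By \cite[Lemma 3.6]{Mil} and its proof, since $a\ne1$, there is a finitely presented group $G_3\supset G_2$ that is the normal closure of $a$. It is an amalgamated product of $G_2*F_2$ and $F_2$, where $F_2$ is free of rank two, and so it is torsion-free. By Step 3, every smooth action of $G_3$ on a closed manifold is trivial. \qed

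\end{document}
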